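\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[]{Invariant topological $3$-manifolds of hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a hyperbolic automorphism of a torus and let $V$ be a closed connected topological manifold in the torus with $A(V)=V$.
A question of Smale asks whether $V$ must be a subtorus up to translation.
We prove that this is so when $\dim V=3$, with no regularity assumption on the embedding and no assumption on periodic points.
More generally, every closed connected $3$-manifold invariant under an Anosov diffeomorphism of an infranilmanifold is a torus.
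We also prove that an invariant compact ANR whose fundamental group is torsion-free and word hyperbolic has dimension at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d=\R^d/\Z^d$ be the $d$-dimensional torus.
An automorphism $A$ of $\T^d$ is {\it hyperbolic} if its matrix has no eigenvalue of modulus $1$.
A subset $V\subset\T^d$ is {\it invariant} if $A(V)=V$.
The obvious invariant manifolds are finite unions of translates of subtori.
Smale asked whether any other compact topological manifold can be invariant.
The question appears in Hirsch~\cite{Hirsch70}, where the first restrictions on the homotopy type of such a manifold are found. For example, it is not a sphere.

Under regularity assumptions the situation is understood.
Franks~\cite{Franks77} showed that a compact invariant set which contains a non-constant $C^2$ arc contains a translate of a subtorus of positive dimension.
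Ma\~n\'e~\cite{Mane78} extended this to rectifiable arcs.
See also Zeghib~\cite{Zeghib95}.
Without regularity there are many more invariant sets, as the constructions of Hancock~\cite{Hancock78} and Przytycki~\cite{Przytycki80} show.
The following result, which builds on Franks~\cite{Franks70}, shows that surfaces of higher genus come close to being invariant.

\begin{thm}[Fathi~\cite{Fathi88}]
\label{thm_Fathi}
Let $f$ be a pseudo-Anosov homeomorphism with orientable foliations on a closed orientable surface $\Sigma$ of genus $g$.
Suppose that the automorphism $A$ of $\T^{2g}=H_1(\Sigma;\R)/H_1(\Sigma;\Z)$ induced by $f$ is hyperbolic.
Then there is a continuous map $\iota:\Sigma\to\T^{2g}$ with $\iota f=A\iota$ which is locally injective away from the singularities.
\end{thm}

\noindent
The injectivity of this map was studied by Band~\cite{Band03} and Barge--Kwapisz~\cite{BK06}.

The restriction of $A$ to an invariant manifold is expansive.
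Vieitez~\cite{Vieitez96} proved that an expansive homeomorphism of a closed $3$-manifold is conjugate to a hyperbolic automorphism of $\T^3$ if topologically hyperbolic periodic points are dense.
See also Artigue--Brum--Potrie~\cite{ABP09}.
Expansivity alone is not enough, since Franks--Robinson~\cite{FR76} constructed an expansive diffeomorphism of $\T^3\#\T^3$.
In this paper we answer Smale's question in dimension $3$.

\begin{theorem}
\label{thm_main}
Let $A$ be an Anosov diffeomorphism of an infranilmanifold, and let $V$ be a subset homeomorphic to a closed connected $3$-manifold with $A(V)=V$.
Then $V$ is homeomorphic to $\T^3$, and $A|_V$ is topologically conjugate to a hyperbolic automorphism.
If $A$ is a hyperbolic automorphism of $\T^d$, then $V$ is a translate of a subtorus.
\end{theorem}

The subset $V$ is allowed to be wildly embedded.
In fact most of the proof does not use injectivity.
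A continuous map is {\it light} if the preimage of each point is totally disconnected.
Embeddings are light, and so is the map in Theorem~\ref{thm_Fathi}.

\begin{theorem}
\label{thm_light}
Let $A$ be a hyperbolic automorphism of a nilmanifold $M$, and let $f$ be a homeomorphism of a closed connected orientable $3$-manifold $V$.
Suppose that there is a light map $\iota:V\to M$ with $\iota f=A\iota$.
Then $\T^3$ is a connected summand of $V$.
Moreover $\iota(V)$ contains an affine $3$-torus on which a power of $A$ acts as a hyperbolic automorphism.
\end{theorem}

Theorem~\ref{thm_light} is special to dimension $3$.
Its analogue in dimension $2$ fails by Theorem~\ref{thm_Fathi}.
Its analogue in each dimension $m\ge4$ fails by taking the product of that example with a hyperbolic automorphism of $\T^{m-2}$.

Our method also applies in all dimensions under an assumption on the fundamental group.

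\begin{theorem}
\label{thm_hyp}
Let $A$ be a hyperbolic automorphism of a nilmanifold $M$, and let $f$ be a homeomorphism of a compact connected ANR $V$.
Suppose that $\pi_1(V)$ has a finite index subgroup which is torsion-free and word hyperbolic.
If there is a light map $\iota:V\to M$ with $\iota f=A\iota$, then $\dim V\le2$.
\end{theorem}

The bound is sharp by Theorem~\ref{thm_Fathi}.
Theorem~\ref{thm_hyp} shows, for instance, that no connected sum of copies of $S^1\times S^{m-1}$ with $m\ge3$ is invariant, although the outer automorphism group of its fundamental group can be very large.
We do not decide Smale's question for surfaces, nor for arbitrary manifolds of dimension at least $4$.

Here is the idea of the proofs.
A conjugacy class in $\pi_1(V)$ which is periodic under $f$ is killed by $\iota$.
After killing enough such classes we are left with a free product of surface groups, a free group and copies of $\Z^3$.
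If no $\Z^3$ is left, then the forward and the backward iterates of $f$ each give a map to a tree, and these two maps almost separate points.
This forces $\dim V\le2$.
If a copy of $\Z^3$ is left, then a degree argument puts a whole $3$-torus inside $\iota(V)$.
For a map homotopic to a single pseudo-Anosov homeomorphism, the use of the two trees goes back to Handel~\cite{Handel85} and Fathi~\cite{Fathi90}.
The idea of bounding dimension by combining forward and backward iterates appears in Ma\~n\'e~\cite{Mane79}.

\section{Preliminaries}

\subsection{Nilmanifolds}
\label{subsection_nil}

Let $\N$ be a simply connected nilpotent Lie group with a left-invariant Riemannian distance $d$.
Let $\Gamma\subset\N$ be a lattice and put $M=\Gamma\backslash\N$.
The group $\Gamma$ is torsion-free.
Let $\alpha$ be an automorphism of $\N$ with $\alpha(\Gamma)=\Gamma$ whose derivative $D\alpha$ has no eigenvalue of modulus $1$.
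The induced map $A:M\to M$ is a {\it hyperbolic automorphism}.
The reader interested only in tori may take $\N=\R^d$.

Each lift of $A$ has the form $\widetilde A(x)=c\,\alpha(x)$ with $c\in\Gamma$.
We put $\alpha'(x)=c\,\alpha(x)c^{-1}$.
Inner automorphisms act trivially on the quotients $\mathfrak n_j/\mathfrak n_{j+1}$ of the lower central series of the Lie algebra.
Hence $D\alpha'$ and $D\alpha$ have the same eigenvalues.
Since $1$ is not among them, induction on the nilpotency class shows that $\widetilde A$ has a fixed point $x_*$.
Then
\begin{equation}
\label{equation_fixed}
\widetilde A(yx_*)=\alpha'(y)x_*\quad\text{for all } y\in\N.
\end{equation}

An {\it affine $3$-torus} in $M$ is the image of a set $\Theta(\R^3)x$, where $x\in\N$ and $\Theta:\R^3\to\N$ is an injective Lie group homomorphism such that $\Theta^{-1}(\Gamma)$ is a lattice.
It is an embedded copy of $\R^3/\Theta^{-1}(\Gamma)$.
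If $M=\T^d$, then it is a translate of a subtorus.

\begin{lem}
\label{lem_twosided}
Given $R,\epsilon>0$, the following holds for all large $n$.
If $x,y\in\N$ satisfy $d(\widetilde A^{n}x,\widetilde A^{n}y)\le R$ and $d(\widetilde A^{-n}x,\widetilde A^{-n}y)\le R$, then $d(x,y)\le\epsilon$.
\end{lem}

\begin{proof}
We have $(\widetilde A^kx)^{-1}\widetilde A^ky=\alpha^k(x^{-1}y)$ for $k\in\Z$.
Put $v=\log(x^{-1}y)$.
Both $D\alpha^nv$ and $D\alpha^{-n}v$ lie in a compact set which depends only on $R$.
The first condition makes the unstable component of $v$ exponentially small in $n$, and the second does the same for the stable component.
\end{proof}

\subsection{Systems}
\label{subsection_systems}

By a {\it system} we mean a triple $(V,f,\iota)$, where $V$ is a compact connected metric ANR, $f$ is a homeomorphism of $V$, and $\iota:V\to M$ is a continuous map with $\iota f=A\iota$.
We are free to replace $f$ and $A$ by the same power, and we will do so without changing notation.

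Let $G=\pi_1(V)$ act on the universal cover $\widetilde V$.
Choose lifts $\widetilde f$ and $\widetilde\iota:\widetilde V\to\N$.
There is a lift $\widetilde A$ with $\widetilde\iota\widetilde f=\widetilde A\,\widetilde\iota$.
We define an automorphism $\phi$ of $G$ and a homomorphism $\theta:G\to\Gamma$ by
$$\widetilde f(\gamma x)=\phi(\gamma)\widetilde f(x),\qquad \widetilde\iota(\gamma x)=\theta(\gamma)\widetilde\iota(x).$$
Then $\theta\phi=\alpha'\theta$.
Another choice of $\widetilde f$ changes $\phi$ by an inner automorphism, and every inner automorphism occurs.

\begin{lem}
\label{lem_periodic}
Let $\gamma\in G$.
If $\theta(\phi^k(\gamma))$ is conjugate to $\theta(\gamma)^{\pm1}$ for some $k\ge1$, then $\theta(\gamma)=1$.
In particular $\theta$ kills every element whose conjugacy class is periodic under $\phi$.
\end{lem}

\begin{proof}
Otherwise $v=\log\theta(\gamma)$ lies in $\mathfrak n_j\setminus\mathfrak n_{j+1}$ for some $j$.
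The assumption gives $D\alpha^kv\equiv\pm v$ modulo $\mathfrak n_{j+1}$.
So $D\alpha$ has an eigenvalue of modulus $1$, a contradiction.
\end{proof}

\subsection{Free products}

Let $S*H$ be a free product of finitely generated groups.
We define $\sigma:S*H\to S$ as follows.
If the normal form of $\gamma$ begins with a syllable in $S$, then $\sigma(\gamma)$ is this syllable.
Otherwise $\sigma(\gamma)=1$.
We have $\sigma(s\gamma)=s\,\sigma(\gamma)$ for $s\in S$.
The next lemma is a form of bounded cancellation, cf.\ Cooper~\cite{Cooper87}.

\begin{lem}
\label{lem_syllable}
If $\psi$ is an automorphism of $S*H$ with $\psi(S)=S$, then the set
$\{\psi(\sigma(\gamma))^{-1}\sigma(\psi(\gamma))\ |\ \gamma\in S*H\}$ is finite.
\end{lem}

\begin{proof}
We use the Cayley graph for the union of finite generating sets of $S$ and $H$.
The map $\sigma$ takes the same value at the two ends of an edge unless both ends lie in $S$.
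In particular $\sigma$ does not increase word length.
Let $\Lambda$ be an integer such that $\psi$ is $\Lambda$-bi-Lipschitz.

The element in the statement does not change if we replace $\gamma$ by $s\gamma$ with $s\in S$.
So we may assume that $\sigma(\gamma)=1$, and we must bound the length of $\sigma(\psi(\gamma))$.
Every path from $\gamma$ to $S$ first meets $S$ at $1$.
Hence a geodesic $1=\gamma_0,\gamma_1,\ldots,\gamma_m=\gamma$ satisfies $d(\gamma_j,S)=j$, and so $d(\psi(\gamma_j),S)\ge j/\Lambda$.
For $j>\Lambda^2$, a geodesic from $\psi(\gamma_j)$ to $\psi(\gamma_{j+1})$ has length at most $\Lambda$, and it therefore misses $S$.
Thus $\sigma(\psi(\gamma))=\sigma(\psi(\gamma_{j_0}))$ for $j_0=\min\{m,\Lambda^2+1\}$.
This element has length at most $\Lambda(\Lambda^2+1)$.
\end{proof}

\subsection{Dimension}

Dimension means covering dimension.
We use the following standard facts on compact metric spaces, see Engelking~\cite{Engelking78}.
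A light map does not lower dimension.
Dimension is subadditive for products, and the dimension of a finite union of compact sets is the maximum of their dimensions.
Finally $\dim Q\le m$ if for every $\delta>0$ there is a map from $Q$ to a compact metric space of dimension at most $m$ whose fibers have diameter less than $\delta$.

\begin{lem}
\label{lem_dimension}
Let $Q$ be a compact metric space and let $j:Q\to\N$ be light.
Suppose that for every $\epsilon>0$ there are $\R$-trees $T^+$, $T^-$ and a continuous map $\tau:Q\to T^+\times T^-$ such that $j$ sends each fiber of $\tau$ to a set of diameter at most $\epsilon$.
Then $\dim Q\le2$.
\end{lem}

\begin{proof}
Fix $\delta>0$.
The space of subcontinua of $Q$ is compact and $j$ is light.
Hence there is $\epsilon>0$ such that every continuum $C\subset Q$ with $\diam j(C)\le\epsilon$ has diameter less than $\delta$.
Take $\tau$ for this $\epsilon$.
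Compact subsets of $\R$-trees have dimension at most $1$, so $\dim\tau(Q)\le2$.
Consider the monotone--light factorization $Q\to Q'\to\tau(Q)$ of $\tau$.
The second map is light, so $\dim Q'\le2$.
The fibers of the first map are the components of the fibers of $\tau$, and they have diameter less than $\delta$.
\end{proof}

\subsection{Surface homeomorphisms and trees}
\label{subsection_trees}

Let $\Sigma$ be a closed surface other than the sphere, possibly non-orientable.
Every automorphism of $\pi_1(\Sigma)$ is induced by a homeomorphism.
We count hyperbolic automorphisms of $\T^2$ as pseudo-Anosov.
By the Nielsen--Thurston classification \cite{Thurston88,Wu87}, a homeomorphism of $\Sigma$ is isotopic to a pseudo-Anosov one, or else some power of it fixes the free homotopy class of a homotopically non-trivial simple closed curve.

Let $\psi$ be pseudo-Anosov with dilatation $\lambda>1$, and let $Y$ be the universal cover of $\Sigma$ with the singular flat metric $d$ defined by the invariant foliations.
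The leaf spaces of the two lifted foliations are $\R$-trees $T_Y^+$ and $T_Y^-$.
Let $d^+$ and $d^-$ be the pseudo-metrics on $Y$ pulled back from these trees.
We choose the signs so that each lift of $\psi$ multiplies $d^{\pm}$ by $\lambda^{\pm1}$.
A flat geodesic realizes both pseudo-distances between its endpoints.
Hence
\begin{equation}
\label{equation_flat}
\max\{d^+,d^-\}\le d\le d^++d^-.
\end{equation}

\section{Groups of surface type and Theorem~\ref{thm_surface}}

\subsubsection*{Groups of surface type and admissible subgroups}
A group is {\it of surface type} if it is a free product of finitely many fundamental groups of closed surfaces and a free group of finite rank.
Let $(V,f,\iota)$ be a system.
A normal subgroup $K$ of $G$ is {\it admissible} if $K\subset\ker\theta$ and $\phi^k(K)=K$ for some $k\ge1$.
After passing to a power, $\phi$ and $\theta$ descend to $G/K$.
We denote the induced maps by the same letters.
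Lemma~\ref{lem_periodic} holds for them as well.

The following theorem is proved in Section~\ref{section_proof}.

\begin{thm}
\label{thm_surface}
Let $(V,f,\iota)$ be a system such that $\iota$ is light.
If $G/K$ is of surface type for some admissible subgroup $K$, then $\dim V\le2$.
\end{thm}

\subsubsection*{Working one factor at a time}
Suppose that $K$ is admissible and
$$G/K=G_1*\cdots*G_m*F,$$
where $F$ is free and each $G_i$ is non-trivial, freely indecomposable and not infinite cyclic.
By the Kurosh subgroup theorem, $\phi$ permutes the conjugacy classes of the $G_i$.
After passing to a power we have $\phi(G_i)=h_iG_ih_i^{-1}$ for some $h_i\in G/K$.
We put
\begin{equation}
\label{equation_phii}
\phi_i(\gamma)=h_i^{-1}\phi(\gamma)h_i.
\end{equation}
This is an automorphism of $G/K$ which preserves $G_i$.
We say that a normal subgroup $K_i$ of $G_i$ is {\it admissible in $G_i$} if it is killed by $\theta$ and preserved by a power of $\phi_i$.

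\begin{lem}
\label{lem_factor}
If $K_i$ is admissible in $G_i$ for each $i$, then the kernel of
$$G\to(G_1/K_1)*\cdots*(G_m/K_m)*F$$
is admissible.
\end{lem}

\begin{proof}
The image of this kernel in $G/K$ is the normal closure of $K_1\cup\cdots\cup K_m$, and it is killed by $\theta$.
For each $k$ the subgroup $\phi^k(K_i)$ is conjugate to $\phi_i^k(K_i)$.
So a power of $\phi$ preserves the normal closure.
\end{proof}

\begin{lem}[Pseudo-Anosov form]
\label{lem_reduced}
In Theorem~\ref{thm_surface} we may assume that
$$G/K=S_1*\cdots*S_k*F,\qquad S_i=\pi_1(\Sigma_i),$$
where $F$ is free of finite rank and each $\phi_i|_{S_i}$ is induced by a pseudo-Anosov homeomorphism $\psi_i$ of the closed surface $\Sigma_i$.
Possibly $k=0$.
\end{lem}

\begin{proof}
We discard the spheres among the surfaces.
Among all admissible subgroups with a quotient of surface type, choose $K$ for which $\sum_ib(\Sigma_i)^2$ is smallest, where $b(\Sigma)=\dim H_1(\Sigma;\Z/2)$.

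Suppose that $\phi_i|_{S_i}$ is not pseudo-Anosov.
Then a power of it fixes the class of a homotopically non-trivial simple closed curve $c\subset\Sigma_i$.
By Lemma~\ref{lem_periodic}, the normal closure of $c$ in $S_i$ is admissible in $S_i$.
Cut $\Sigma_i$ along $c$ and cap off the boundary with disks.
The quotient of $S_i$ by $c$ is the free product of the fundamental groups of the resulting surfaces, with an extra factor $\Z$ if $c$ is two-sided and non-separating.
If $c$ does not separate, then $b$ decreases.
If $c$ separates, then $b(\Sigma_i)$ is split into two positive summands.
In both cases Lemma~\ref{lem_factor} gives an admissible subgroup with a smaller value of $\sum b^2$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm_surface}}
\label{section_proof}

Throughout this section $\overline G=G/K$ is as in Lemma~\ref{lem_reduced}.
Let $\widehat V=\widetilde V/K$.
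We have induced maps $\widehat f:\widehat V\to\widehat V$ and $\widehat\iota:\widehat V\to\N$ with $\widehat\iota\widehat f=\widetilde A\,\widehat\iota$.
We fix a compact set $Q_0\subset\widehat V$ whose $\overline G$-translates cover $\widehat V$.

\subsection{A model space}

Take a rose with fundamental group $F$.
For each $i$, join its vertex by an edge to a point of $\Sigma_i$.
We give each edge length $1$, and we give $\Sigma_i$ the flat metric defined by $\psi_i$.
The resulting complex is aspherical with fundamental group $\overline G$.
Let $X$ be its universal cover.
The group $\overline G$ acts on $X$ properly, cocompactly and by isometries.
Since $V$ has the homotopy type of a CW complex, there is a continuous $\overline G$-equivariant map
$$g:\widehat V\to X.$$

\begin{lem}
\label{lem_compare}
For each $D>0$ there is $R>0$ such that $d(g(a),g(b))\le D$ implies $d(\widehat\iota(a),\widehat\iota(b))\le R$ for $a,b\in\widehat V$.
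\end{lem}

\begin{proof}
By equivariance we may assume that $a\in Q_0$ and $b\in\gamma Q_0$ for some $\gamma\in\overline G$.
Since the action on $X$ is proper, $\gamma$ lies in a finite set which depends only on $D$.
\end{proof}

We call a component of the preimage of some $\Sigma_i$ in $X$ a {\it sheet}.
For a sheet $Y$, let $\pi_Y:X\to Y$ be the retraction which collapses each component of $X\setminus Y$ to the point where it is attached.
It is $1$-Lipschitz.

Let $o\in X$ be the base lift of the vertex of the rose.
Let $Y_i$ be the sheet stabilized by $S_i$, and let $y_i=\pi_{Y_i}(o)$.
Write $\sigma_i:\overline G\to S_i$ for the map of Lemma~\ref{lem_syllable}, where $H$ is the free product of the other factors.
Then
\begin{equation}
\label{equation_projection}
\pi_{Y_i}(\gamma o)=\sigma_i(\gamma)y_i\quad\text{for }\gamma\in\overline G.
\end{equation}

Choose a lift $\Psi_i:Y_i\to Y_i$ of $\psi_i$ such that $\Psi_is=\phi_i(s)\Psi_i$ for $s\in S_i$.
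For a sheet $Y=\gamma Y_i$ we put
$$Y'=\phi(\gamma)h_iY_i,\qquad \Psi_Y=\phi(\gamma)h_i\Psi_i\gamma^{-1}:Y\to Y'.$$
By (\ref{equation_phii}), these do not change if $\gamma$ is replaced by $\gamma s$ with $s\in S_i$.
The assignment $Y\mapsto Y'$ is a permutation of the set of sheets.
The map $\Psi_Y$ multiplies $d^\pm$ by $\lambda_i^{\pm1}$, where $\lambda_i$ is the dilatation of $\psi_i$.

\subsection{Projections to sheets}

An orbit of $\widehat f$ need not stay near any sheet.
Nevertheless its projections to the sheets follow the pseudo-Anosov dynamics.

\begin{lem}
\label{lem_follow}
There is a constant $C$ such that
$$d\bigl(\pi_{Y'}g\widehat f(x),\ \Psi_Y\pi_Yg(x)\bigr)\le C$$
for every sheet $Y$ and every $x\in\widehat V$.
\end{lem}

\begin{proof}
The left-hand side does not change if we replace $(Y,x)$ by $(\gamma Y,\gamma x)$.
So we may assume that $Y=Y_i$.
We write $a\approx b$ if the distance between $a$ and $b$ is bounded independently of $x$.

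Take $\delta\in\overline G$ with $x\in\delta Q_0$.
Then $g(x)\approx\delta o$ and
$$g\widehat f(x)\approx\phi(\delta)o=h_i\phi_i(\delta)h_i^{-1}o\approx h_i\phi_i(\delta)o.$$
The retractions and $\Psi_i$ are Lipschitz.
By (\ref{equation_projection}) we obtain
$$\pi_{Y'}g\widehat f(x)\approx h_i\,\sigma_i(\phi_i(\delta))\,y_i,\qquad
\Psi_Y\pi_Yg(x)\approx h_i\,\phi_i(\sigma_i(\delta))\,\Psi_i(y_i).$$
The two right-hand sides are a bounded distance apart by Lemma~\ref{lem_syllable}.
\end{proof}

\begin{lem}
\label{lem_thin}
Let $Q\subset\widehat V$ be compact.
There is a constant $D$ such that the $d^-$-diameter of $\pi_Yg\widehat f^{\,n}(Q)$ is at most $D$ for every sheet $Y$ and every $n\ge0$.
\end{lem}

\begin{proof}
Let $D_n$ be the supremum of these diameters over all sheets, and put $\lambda=\min_i\lambda_i$.
By (\ref{equation_flat}) we have $D_0\le\diam g(Q)$.
Every sheet is of the form $Y'$, so Lemma~\ref{lem_follow} gives $D_{n+1}\le\lambda^{-1}D_n+2C$.
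Thus we can take $D=\diam g(Q)+2C/(1-\lambda^{-1})$.
\end{proof}

\subsection{Maps to a product of two trees}

Let $T^+$ be the space obtained from $X$ by replacing each sheet $Y$ with the tree $T_Y^+$, where each edge that was attached to a point of $Y$ is now attached to its image.
With the path metric, $T^+$ is an $\R$-tree, and the natural map $p^+:X\to T^+$ is $1$-Lipschitz.
Two distinct points of $X$ have the same image only if they lie in one sheet and their $d^+$-distance is $0$.
We define $p^-:X\to T^-$ in the same way using the trees $T_Y^-$.

\begin{proof}[Proof of Theorem~\ref{thm_surface}]
Let $Q\subset\widehat V$ be compact.
For $n\ge0$ consider the continuous map
$$\tau_n=(p^+g\widehat f^{\,n},\ p^-g\widehat f^{\,-n}):Q\to T^+\times T^-.$$
Suppose that $\tau_n(x)=\tau_n(y)$.
The points $g\widehat f^{\,n}(x)$ and $g\widehat f^{\,n}(y)$ either coincide, or lie in one sheet $Y$ with $d^+$-distance $0$.
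In the second case they are fixed by $\pi_Y$, so their $d^-$-distance is at most $D$ by Lemma~\ref{lem_thin}.
In both cases their distance in $X$ is at most $D$ by (\ref{equation_flat}).
Lemma~\ref{lem_compare} then gives
$$d\bigl(\widetilde A^n\widehat\iota(x),\widetilde A^n\widehat\iota(y)\bigr)
=d\bigl(\widehat\iota\widehat f^{\,n}(x),\widehat\iota\widehat f^{\,n}(y)\bigr)\le R,$$
where $R$ does not depend on $n$, $x$ or $y$.

The same argument applies to $f^{-1}$ with the roles of $d^+$ and $d^-$ exchanged.
After enlarging $R$, it gives the same inequality with $-n$ in place of $n$.
By Lemma~\ref{lem_twosided}, for any $\epsilon>0$ and all large $n$, the map $\widehat\iota$ sends each fiber of $\tau_n$ to a set of diameter at most $\epsilon$.

The map $\widehat\iota$ is light because $\iota$ is light and $\widehat V\to V$ is a covering.
Hence $\dim Q\le2$ by Lemma~\ref{lem_dimension}.
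Finally $V$ is a finite union of homeomorphic images of compact subsets of $\widehat V$, and so $\dim V\le2$.
\end{proof}

\section{Toral summands}

We now treat the one kind of summand of a $3$-manifold to which Theorem~\ref{thm_surface} does not apply.
In this section $\iota$ need not be light.

\begin{thm}
\label{thm_torus}
Let $(V,f,\iota)$ be a system such that $V=\T^3\#V'$ is a closed orientable $3$-manifold.
Write $G=Z*H$, where $Z=\Z^3$ is the fundamental group of the summand $\T^3$.
If $\theta$ is injective on $Z$, then $\iota(V)$ contains an affine $3$-torus on which a power of $A$ acts as a hyperbolic automorphism.
\end{thm}

After passing to a power and changing the lift $\widetilde f$, we may assume that $\phi(Z)=Z$.
Let $L\in GL(3,\Z)$ be the restriction of $\phi$ to $Z$.
The subgroup $\theta(Z)$ of $\N$ is discrete and free abelian of rank $3$.
Hence $\theta|_Z$ extends to an injective homomorphism $\Theta:\R^3\to\N$, and $\Theta L=\alpha'\Theta$.
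In particular $L$ is hyperbolic.
Let $P^u$ and $P^s$ be the projections of $\R^3$ onto the unstable and stable subspaces of $L$.
Both are non-zero since $\det L=\pm1$.

Let $x_*$ be the fixed point of $\widetilde A$.
By (\ref{equation_fixed}),
\begin{equation}
\label{equation_torus}
\widetilde A(\Theta(y)x_*)=\Theta(Ly)x_*\quad\text{for }y\in\R^3.
\end{equation}
So the image $\T$ of $\Theta(\R^3)x_*$ in $M$ is an affine $3$-torus on which $A$ acts by $L$.
We will prove that $\T\subset\iota(V)$.

The manifold $V$ contains a copy of $\T^3$ minus an open ball.
Let $Y\subset\widetilde V$ be the component of its preimage which is stabilized by $Z$.
It is a copy of $\R^3$ minus disjoint open balls centered at the points of $Z$.
Each boundary sphere of $Y$ separates $\widetilde V$.
Collapsing each of these spheres, together with everything beyond it, to the corresponding point of $Z$ gives a $Z$-equivariant map
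$$\pi:\widetilde V\to\R^3.$$
It sends the interior of $Y$ homeomorphically onto $\R^3\setminus Z$, and it sends the rest of $\widetilde V$ to $Z$.
We take $\pi$ to be Lipschitz for a Riemannian metric lifted from $V$.
For a base point $x_0$ on the sphere over $0$ we have $\pi(\gamma x_0)=\sigma(\gamma)$ for all $\gamma\in G$.

\begin{lem}
\label{lem_pseudo}
There is a constant $C$ such that $|\pi\widetilde f(x)-L\pi(x)|\le C$ for all $x\in\widetilde V$.
\end{lem}

\begin{proof}
Each $x$ lies in a translate $\gamma Q_0$ of a fixed compact set $Q_0$.
Then $\pi(x)$ is a bounded distance from $\sigma(\gamma)$.
Also $\widetilde f(x)\in\phi(\gamma)\widetilde f(Q_0)$, so $\pi\widetilde f(x)$ is a bounded distance from $\sigma(\phi(\gamma))$.
Now apply Lemma~\ref{lem_syllable}.
\end{proof}

For $n\ge1$ we define a finite-time version of the semiconjugacy of Franks~\cite{Franks70} by
$$h_n(x)=L^{-n}P^u\pi\widetilde f^{\,n}(x)+L^nP^s\pi\widetilde f^{\,-n}(x).$$
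The map $h_n:\widetilde V\to\R^3$ is continuous, and $h_n(zx)=z+h_n(x)$ for $z\in Z$.

\begin{lem}
\label{lem_onto}
The image of $h_n$ contains almost every point of $\R^3$.
\end{lem}

\begin{proof}
Let $W=\widetilde V/Z$.
This is an orientable $3$-manifold, in general non-compact.
The maps $(1-t)\pi+th_n$ for $0\le t\le1$ descend to a homotopy $k_t:W\to\R^3/Z$.

Since $\widetilde f$ descends to a homeomorphism of $W$, the set
$$E=Y\cup\widetilde f^{\,n}(Y)\cup\widetilde f^{\,-n}(Y)$$
is $Z$-invariant and $E/Z$ is compact.
Choose a compact $3$-dimensional submanifold $W_0\subset W$ which contains $E/Z$ in its interior.
Outside $E$, the maps $\pi$, $\pi\widetilde f^{\,n}$ and $\pi\widetilde f^{\,-n}$ take values in $Z$, so they are locally constant.
Hence each $k_t$ is constant on each component of $\partial W_0$.
The union $J$ of the sets $k_t(\partial W_0)$ is therefore a finite union of straight arcs.

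Take $y\in\R^3/Z$ outside $J\cup\{0\}$.
The degree of $k_t|_{W_0}$ over $y$ is defined and does not depend on $t$.
For $t=0$ it is $\pm1$, because $k_0$ is a homeomorphism over the complement of $0$.
Thus $y$ lies in the image of $k_1$.
The lemma follows by equivariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_torus}]
By Lemma~\ref{lem_onto}, almost every $y\in\R^3$ lies in the image of $h_n$ for every $n$ and satisfies
\begin{equation}
\label{equation_generic}
P^uy\notin P^u(Z),\qquad P^sy\notin P^s(Z).
\end{equation}
Fix such a point $y$ and an integer $n\ge 1$, and take $x\in\widetilde V$ with $h_n(x)=y$.

Put $e_j=\pi\widetilde f^{\,j}(x)-L^jy$ for $j\in\Z$.
By the definition of $h_n$ we have $P^ue_n=0$ and $P^se_{-n}=0$.
By Lemma~\ref{lem_pseudo} we have $|e_{j+1}-Le_j|\le C$.
Summing these errors forward from $j=-n$ in the stable subspace, and backward from $j=n$ in the unstable subspace, we get
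\begin{equation}
\label{equation_error}
|e_n|,\ |e_{-n}|\le C':=C\sum_{j\ge0}\bigl(\|L^jP^s\|+\|L^{-j}P^u\|\bigr).
\end{equation}

Next we claim that $\widetilde f^{\,n}(x)$ and $\widetilde f^{\,-n}(x)$ lie in $Y$.
If $\widetilde f^{\,n}(x)\notin Y$, then $\pi\widetilde f^{\,n}(x)\in Z$, and so $P^uy\in L^{-n}P^u(Z)=P^u(Z)$.
This contradicts (\ref{equation_generic}).
The argument for $\widetilde f^{\,-n}(x)$ is the same.

The function $w\mapsto d(\widetilde\iota(w),\Theta(\pi(w))x_*)$ is $Z$-invariant and $Y/Z$ is compact.
So it is bounded on $Y$ by a constant $C''$.
Using (\ref{equation_torus}), (\ref{equation_error}) and the left-invariance of $d$, we have for $j=\pm n$
\begin{align*}
d\bigl(\widetilde A^j\widetilde\iota(x),\widetilde A^j(\Theta(y)x_*)\bigr)
&=d\bigl(\widetilde\iota\widetilde f^{\,j}(x),\Theta(L^jy)x_*\bigr)\\
&\le C''+\max_{|v|\le C'}d(\Theta(v)x_*,x_*).
\end{align*}
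The bound does not depend on $n$.
Letting $n\to\infty$, we see from Lemma~\ref{lem_twosided} that $\Theta(y)x_*$ lies in the closure of $\widetilde\iota(\widetilde V)$.
Thus the compact set $\iota(V)$ contains a dense subset of $\T$, and so it contains $\T$.
\end{proof}

\section{Application}

We finish by proving Theorems~\ref{thm_hyp}, \ref{thm_light} and \ref{thm_main}, in this order.

\subsection{Hyperbolic groups}

We need the following form of the JSJ decomposition.

\begin{thm}[Sela~\cite{Sela97}, Bowditch~\cite{Bowditch98}, Levitt~\cite{Levitt05}]
\label{thm_JSJ}
Let $H$ be a one-ended torsion-free hyperbolic group which is not a closed surface group.
Then $H$ is the fundamental group of a finite graph of groups, possibly a single vertex, with infinite cyclic edge groups and with the following properties.
\begin{enumerate}
\item[(1)]
Some of the vertices are surface vertices.
The group of a surface vertex is the fundamental group of a compact surface with boundary, and the incident edge groups are conjugate into its boundary subgroups.
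\item[(2)]
Every automorphism of $H$ has a power which agrees with a conjugation on each non-surface vertex group and preserves the conjugacy class of each boundary subgroup.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_hyp}]
The homeomorphism $f$ lifts to the cover of $V$ given by a characteristic subgroup of finite index.
Passing to such a cover preserves the dimension of $V$ and the lightness of $\iota$.
So we may assume that $G$ is torsion-free and hyperbolic.
Write $G=G_1*\cdots*G_m*F$, where $F$ is free and each $G_i$ is one-ended and hyperbolic.

If $G_i$ is a closed surface group, let $K_i$ be trivial.
Otherwise let $K_i$ be the normal closure in $G_i$ of the non-surface vertex groups and the boundary subgroups in Theorem~\ref{thm_JSJ}.
By Theorem~\ref{thm_JSJ}(2) and Lemma~\ref{lem_periodic}, it is admissible in $G_i$.
It contains all edge groups.
Hence $G_i/K_i$ is the free product of the fundamental group of the underlying graph and the fundamental groups of the surfaces with their boundaries capped off.
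In particular it is of surface type.
The conclusion follows from Lemma~\ref{lem_factor} and Theorem~\ref{thm_surface}.
\end{proof}

\subsection{Three-manifolds}

We refer to \cite{AFW15,Jaco80} for the prime decomposition, the JSJ decomposition, geometrization and the uniqueness of Seifert fibrations.
Let $(V,f,\iota)$ be a system such that $V$ is a closed orientable $3$-manifold.
The prime decomposition gives
$$G=G_1*\cdots*G_m*F,\qquad G_i=\pi_1(V_i),$$
where $F$ is free and each $V_i\ne S^3$ is closed, orientable and irreducible.
Each $G_i$ is non-trivial, freely indecomposable and not infinite cyclic.

\begin{lem}
\label{lem_prime}
If $V_i$ is not $\T^3$, then there is a subgroup $K_i$ admissible in $G_i$ such that $G_i/K_i$ is of surface type.
\end{lem}

\begin{proof}
We separate the proof according to the first Betti number.

Suppose first that $b_1(V_i)\le1$.
Then $\theta(G_i)$ is a finitely generated torsion-free nilpotent group with first Betti number at most $1$.
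Such a group is cyclic, because its Mal'cev Lie algebra is generated by one element.
Take $\gamma\in G_i$ such that $\theta(\gamma)$ is a generator.
Since $\phi_i$ preserves $G_i$ and $\ker\theta$, we have $\theta(\phi_i(\gamma))=\theta(\gamma)^{\pm1}$.
So $\theta(\gamma)=1$ by Lemma~\ref{lem_periodic}, and we take $K_i=G_i$.

Suppose next that $b_1(V_i)\ge2$.
Then $V_i$ is Haken, and by Waldhausen~\cite{Waldhausen68} the automorphism $\phi_i|_{G_i}$ is induced by a homeomorphism $h$ of $V_i$.
The manifold $V_i$ is neither flat nor a Sol manifold, since those other than $\T^3$ have $b_1\le1$.
Hence each piece of its JSJ decomposition, which may be $V_i$ itself, is either hyperbolic or Seifert fibered with at most two Seifert fibrations up to isotopy.
We fix a fibration on each Seifert piece.
After taking a power and an isotopy, $h$ preserves each piece and each JSJ torus, and it preserves the fibration of each Seifert piece up to isotopy.

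Let $K_i$ be the normal subgroup of $G_i$ generated by the fundamental groups of the hyperbolic pieces, those of the JSJ tori, and all regular and singular fibers of the Seifert pieces.
It is preserved by $h$.
We check that it is killed by $\theta$.
\begin{itemize}
\item
The fundamental group of a hyperbolic piece has finite outer automorphism group by Mostow--Prasad rigidity.
So it is killed by Lemma~\ref{lem_periodic}.
\item
The conjugacy class of a regular fiber is periodic, so it is killed.
A singular fiber has a power which is a regular fiber.
It is killed because $\Gamma$ is torsion-free.
\item
Consider a JSJ torus in the boundary of a Seifert piece.
Its fundamental group has a basis $t,c$, where $t$ is a regular fiber.
Up to conjugation $h$ sends $c$ to $c^{\pm1}t^j$ for some $j$.
Since $\theta(t)=1$, Lemma~\ref{lem_periodic} gives $\theta(c)=1$.
Any other JSJ torus lies in a hyperbolic piece.
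\end{itemize}
Thus $K_i$ is admissible in $G_i$.

For each Seifert piece, take the underlying surface of the base orbifold and cap off its boundary with disks.
The quotient $G_i/K_i$ is the free product of the fundamental groups of these closed surfaces and the fundamental group of the JSJ graph.
So it is of surface type.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_light}]
We claim that there is an index $i$ such that $V_i=\T^3$ and $\theta$ is injective on $G_i$.
Suppose not.
If $V_i=\T^3$, put $K_i=G_i\cap\ker\theta$.
This subgroup is admissible in $G_i$.
The quotient $G_i/K_i\cong\theta(G_i)$ is free abelian of rank at most $2$, so it is of surface type.
For the other summands take $K_i$ as in Lemma~\ref{lem_prime}.
Lemma~\ref{lem_factor} and Theorem~\ref{thm_surface} now give $\dim V\le2$, which is absurd.
This proves the claim, and Theorem~\ref{thm_torus} completes the proof.
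\end{proof}

We use two more known results.
Every Anosov diffeomorphism of a nilmanifold is topologically conjugate to a hyperbolic automorphism (Franks~\cite{Franks70}, Manning~\cite{Manning74}).
Every homeomorphism of a torus which commutes with a hyperbolic automorphism is affine (Adler--Palais~\cite{AP65}).

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Suppose first that $A$ is a hyperbolic automorphism of a nilmanifold $M$.
Let $V^+$ be $V$ if $V$ is orientable, and its orientation double cover otherwise.
The homeomorphism $A|_V$ lifts to $V^+$, and the map $V^+\to V\subset M$ is light.
By Theorem~\ref{thm_light}, $V$ contains an affine $3$-torus $\T$ on which a power of $A$ acts as a hyperbolic automorphism.
The set $\T$ is compact, and it is open in $V$ by invariance of domain.
Hence $V=\T$.
For $M=\T^d$ this is the last assertion of the theorem.

In general the infranilmanifold has a finite regular cover by a nilmanifold $M$, given by a characteristic subgroup.
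The diffeomorphism $A$ lifts to an Anosov diffeomorphism of $M$, which is conjugate to a hyperbolic automorphism.
Let $V'$ be a component of the preimage of $V$, and let $\Delta$ be the deck group of the regular cover $V'\to V$.
Some power of the lift preserves $V'$ and commutes with $\Delta$.
By the first paragraph we can identify $V'$ with $\T^3$ so that a further power acts as a hyperbolic automorphism $L$.

The elements of $\Delta$ commute with $L$, so they are affine.
The characteristic polynomial of $L$ is an irreducible cubic, since $\pm1$ are not roots.
So the rational matrices commuting with $L$ form a cubic field, whose only roots of unity are $\pm1$.
Hence the linear part of each element of $\Delta$ is $\pm I$.
An affine map of $\T^3$ with linear part $-I$ has a fixed point, and $\Delta$ acts freely.
Thus $\Delta$ consists of translations.

It follows that $V$ is a torus on which a power of $A|_V$ is a hyperbolic automorphism.
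The map $A|_V$ commutes with this power, so it is affine, and its linear part is hyperbolic.
It is conjugate to its linear part by a translation.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP65}
R.~L.~Adler and R.~Palais,
Homeomorphic conjugacy of automorphisms on the torus,
Proc. Amer. Math. Soc. 16 (1965), 1222--1225.

\bibitem{ABP09}
A.~Artigue, J.~Brum and R.~Potrie,
Local product structure for expansive homeomorphisms,
Topology Appl. 156 (2009), 674--685.

\bibitem{AFW15}
M.~Aschenbrenner, S.~Friedl and H.~Wilton,
3-manifold groups,
EMS Series of Lectures in Mathematics, European Mathematical Society, Z\"urich, 2015.

\bibitem{Band03}
G.~Band,
Identifying points of a pseudo-Anosov homeomorphism,
Fund. Math. 180 (2003), 185--198.

\bibitem{BK06}
M.~Barge and J.~Kwapisz,
Hyperbolic pseudo-Anosov maps almost everywhere embed into a toral automorphism,
Ergodic Theory Dynam. Systems 26 (2006), 961--972.

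\bibitem{Bowditch98}
B.~H.~Bowditch,
Cut points and canonical splittings of hyperbolic groups,
Acta Math. 180 (1998), 145--186.

\bibitem{Cooper87}
D.~Cooper,
Automorphisms of free groups have finitely generated fixed point sets,
J. Algebra 111 (1987), 453--456.

\bibitem{Engelking78}
R.~Engelking,
Dimension theory,
North-Holland, Amsterdam, 1978.

\bibitem{Fathi88}
A.~Fathi,
Some compact invariant sets for hyperbolic linear automorphisms of torii,
Ergodic Theory Dynam. Systems 8 (1988), 191--204.

\bibitem{Fathi90}
A.~Fathi,
Homotopical stability of pseudo-Anosov diffeomorphisms,
Ergodic Theory Dynam. Systems 10 (1990), 287--294.

\bibitem{Franks70}
J.~Franks,
Anosov diffeomorphisms,
Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc. (1970), 61--93.

\bibitem{Franks77}
J.~Franks,
Invariant sets of hyperbolic toral automorphisms,
Amer. J. Math. 99 (1977), 1089--1095.

\bibitem{FR76}
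J.~Franks and C.~Robinson,
A quasi-Anosov diffeomorphism that is not Anosov,
Trans. Amer. Math. Soc. 223 (1976), 267--278.

\bibitem{Hancock78}
S.~G.~Hancock,
Construction of invariant sets for Anosov diffeomorphisms,
J. London Math. Soc. (2) 18 (1978), 339--348.

\bibitem{Handel85}
M.~Handel,
Global shadowing of pseudo-Anosov homeomorphisms,
Ergodic Theory Dynam. Systems 5 (1985), 373--377.

\bibitem{Hirsch70}
M.~W.~Hirsch,
On invariant subsets of hyperbolic sets,
Essays on Topology and Related Topics, Springer (1970), 126--135.

\bibitem{Jaco80}
W.~Jaco,
Lectures on three-manifold topology,
CBMS Regional Conference Series in Mathematics 43, Amer. Math. Soc., 1980.

\bibitem{Levitt05}
G.~Levitt,
Automorphisms of hyperbolic groups and graphs of groups,
Geom. Dedicata 114 (2005), 49--70.

\bibitem{Mane78}
R.~Ma\~n\'e,
Invariant sets of Anosov's diffeomorphisms,
Invent. Math. 46 (1978), 147--152.

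\bibitem{Mane79}
R.~Ma\~n\'e,
Expansive homeomorphisms and topological dimension,
Trans. Amer. Math. Soc. 252 (1979), 313--319.

\bibitem{Manning74}
A.~Manning,
There are no new Anosov diffeomorphisms on tori,
Amer. J. Math. 96 (1974), 422--429.

\bibitem{Przytycki80}
F.~Przytycki,
Construction of invariant sets for Anosov diffeomorphisms and hyperbolic attractors,
Studia Math. 68 (1980), 199--213.

\bibitem{Sela97}
Z.~Sela,
Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank $1$ Lie groups II,
Geom. Funct. Anal. 7 (1997), 561--593.

\bibitem{Thurston88}
W.~P.~Thurston,
On the geometry and dynamics of diffeomorphisms of surfaces,
Bull. Amer. Math. Soc. (N.S.) 19 (1988), 417--431.

\bibitem{Vieitez96}
J.~L.~Vieitez,
Expansive homeomorphisms and hyperbolic diffeomorphisms on $3$-manifolds,
Ergodic Theory Dynam. Systems 16 (1996), 591--622.

\bibitem{Waldhausen68}
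F.~Waldhausen,
On irreducible $3$-manifolds which are sufficiently large,
Ann. of Math. (2) 87 (1968), 56--88.

\bibitem{Wu87}
Y.-Q.~Wu,
Canonical reducing curves of surface homeomorphism,
Acta Math. Sinica (N.S.) 3 (1987), 305--313.

\bibitem{Zeghib95}
A.~Zeghib,
Subsystems of Anosov systems,
Amer. J. Math. 117 (1995), 1431--1448.

\end{thebibliography}
\end{document}
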